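\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\eto}{\mathrm{e}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Radial Variables for Twisted Determinants\\
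with applications to the localization length\\ of disordered wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
According to Thouless, the localization length of a disordered wire is at most
proportional to the number $W$ of sites in its cross-section.
We prove this for the Anderson model with Cauchy disorder, with an explicit
constant, and for regular positive densities with finite logarithmic integral.
For every regular positive density, including the Gaussian, we obtain the bound
$W^{1+o(1)}$. The results hold at all energies and disorder strengths, for strips
and for bars of any dimension, and they bound the whole Lyapunov spectrum from below.
The proof compares two determinants, with and without an imaginary gauge field.
At each site the disorder couples to their ratio through a single radial
variable, and this lets us exchange disorder for absorption.
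\end{abstract}

\section{Introduction}

A long-standing problem in the theory of random Schr\"odinger operators is to
determine how the localization length of a wire depends on its thickness.
A thick metallic wire obeys Ohm's law over long distances, but it becomes an
insulator if it is long enough. We study the Anderson model of such a wire. It
acts on $\ell^2(\Z;\C^W)$ by
\begin{align}\label{eq:model}
(H\psi)_n\coloneqq\psi_{n+1}+\psi_{n-1}+(B+V_n)\psi_n .
\end{align}
Here $B$ is a real symmetric $W\times W$ matrix, and the $V_n$ are diagonal
matrices whose entries are independent with a common bounded density $\rho$. We
always assume $\int\log(1+|v|)\rho(v)\diff v<\infty$. If $B$ is the adjacency
matrix of a path, we get the strip $\Z\times\{1,\dots,W\}$. If it is that of a
cube, we get the bar $\Z\times\{1,\dots,L\}^{d-1}$, with $W=L^{d-1}$.

Solutions of $H\psi=E\psi$, $E\in\R$, are propagated by the symplectic matrices
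\begin{align*}
T^{(n)}\coloneqq T_n\cdots T_1,\qquad
T_j\coloneqq\begin{pmatrix}E-B-V_j&-1\\1&0\end{pmatrix}.
\end{align*}
Write $\sigma_1\geq\sigma_2\geq\dots$ for the singular values of a matrix. The
non-negative Lyapunov exponents, in \emph{increasing} order, are
\begin{align*}
\gamma_k(E)\coloneqq\lim_{n\to\infty}\tfrac1n\,\E\big[\log\sigma_{W+1-k}(T^{(n)})\big],
\qquad k=1,\dots,W,
\end{align*}
and $\xi(E)\coloneqq1/\gamma_1(E)$ is the localization length.

Thouless \cite{Tho77} argued that localization sets in when the Ohmic resistance
of the wire becomes of order one, so that $\xi\leq CW$. The theories of
Dorokhov \cite{Dor82}, Efetov and Larkin \cite{EL83}, and Mello, Pereyra and Kumar
\cite{MPK88} develop this picture, see \cite{Bee97}. In a metallic wire the small
exponents should be equally spaced, and in general one expects
\begin{align}\label{eq:conj}
\gamma_k(E)\geq c\,\frac kW,\qquad\text{with $c>0$ independent of $k$ and $W$.}
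\end{align}

For fixed $W$, positivity of $\gamma_1$ and localization are known in great
generality \cite{KS88,GM89,KLS90,MS22}, but these proofs give no control of the
dependence on $W$. Schulz-Baldes \cite{SB04} computed $\gamma_1$ perturbatively,
for disorder that is small in terms of $W$. At fixed disorder, the best general
bound we know of in the literature is Bourgain's estimate for the strip,
$\xi\leq\exp(CW\log^4W)$ \cite{Bou13}; see also \cite{BGV15}. Polynomial bounds
are available for random band and block matrices \cite{Sch09,Dro25,Yin26}. Those
models have of order $W^2$ random entries in each slice, while \eqref{eq:model}
has only $W$. The recent preprint \cite{Ope26} concerns the spectral type on $\Z^2$
for the uniform distribution, and is not used here.

One way to reach the Lyapunov exponents is the imaginary gauge field of Hatano and
Nelson \cite{HN96}. Let $\Lambda$ be a finite set, $A$ a real symmetric matrix
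indexed by $\Lambda$, and $V,u\in\R^\Lambda$, regarded as diagonal matrices. For
$\eta>0$ define
\begin{align}\label{eq:F}
M\coloneqq A+V,\qquad K\coloneqq\eto^{u}M\eto^{-u},\qquad
F(\eta,u,V)\coloneqq\frac12\log\frac{\det(\eta^2+K^tK)}{\det(\eta^2+M^2)}.
\end{align}
We call $u$ the twist and $\eta$ the absorption. It is a known principle that a
twist of slope $g$ detects the exponents below $g$ (cf.\ \cite{GK98,Mol09}). We
need it in the following form.

\begin{prop}\label{prop:count}
Let $\Lambda=\{1,\dots,n\}\times\{1,\dots,W\}$, let $M$ be the restriction of $H-E$
to $\Lambda$, and let $u=gj$ on the $j$-th slice, where $g>0$. For all $\eta>0$ and
$k\leq W$,
\begin{align}\label{eq:count}
kg-\sum_{j=1}^k\gamma_j(E)\leq
\liminf_{n\to\infty}\tfrac1n\,\E[F(\eta,u,V)]+\pi\|\rho\|_\infty\,\eta W .
\end{align}
\end{prop}

\begin{rem}
A bound $\E[F]\leq Cg^2|\Lambda|$ that is uniform in $\eta$ therefore implies
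\eqref{eq:conj}: take $g=k/(2CW)$. Without disorder there is no such bound.
\end{rem}

\begin{proof}
Almost surely $M$ is invertible. Let $\Psi_j$ be the matrix solution of
$H\Psi=E\Psi$ with $\Psi_0=0$ and $\Psi_1=1$. Then $\Psi_{n+1}$ is the upper left block
of $T^{(n)}$, and the $(1,n)$ block of $M^{-1}$ is $-\Psi_{n+1}^{-1}$. The $(n,1)$
block of $K^{-1}$ is its transpose multiplied by $\eto^{g(n-1)}$. Passing to a
submatrix does not increase singular values, so
\[
\sigma_j(K^{-1})\geq\frac{\eto^{g(n-1)}}{\sigma_{W+1-j}(\Psi_{n+1})}
\geq\frac{\eto^{g(n-1)}}{\sigma_{W+1-j}(T^{(n)})},\qquad j\leq W .
\]
Since $\det K=\det M$, this gives
\begin{align*}
\frac12\log\frac{\det(\eta^2+K^tK)}{\det M^2}
&=\frac12\sum_j\log\big(1+\eta^2\sigma_j(K^{-1})^2\big)\\
&\geq\sum_{j=1}^k\Big(\log\eta+g(n-1)-\log\sigma_{W+1-j}(T^{(n)})\Big).
\end{align*}
On the other hand $\int\im(M-is)^{-1}_{yy}\diff V_y=\pi$ for $s>0$, and hence
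\[
\E\Big[\frac12\log\frac{\det(\eta^2+M^2)}{\det M^2}\Big]
=\int_0^\eta\E\big[\im\trace(M-is)^{-1}\big]\diff s\leq\pi\|\rho\|_\infty\,\eta\,nW .
\]
Subtract, divide by $n$ and let $n\to\infty$.
\end{proof}

Our goal is to prove the quadratic bound on $\E[F]$. Like
Disertori and Lager \cite{DL20}, we treat Cauchy disorder as an absorption. Their supersymmetric polar coordinates write an
averaged ratio of determinants as a sum of bulk and boundary terms. In these terms
the disorder appears only through its Fourier transform $\hat\rho(r^2)$ at real
radial variables, so no moments are needed. For the Cauchy law
$\hat\rho(r^2)=\eto^{-\lambda r^2}$, which is an absorption, and Lloyd's formula
\cite{Llo69} follows. Questions about localization involve retarded and advanced
Green's functions together. There the representation of \cite{DL20} contains
$\eto^{-\lambda|r^2-\tilde r^2|}$, and the absolute value cannot be dropped.

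The function $F$ also involves both kinds of Green's functions. We observe that it
nevertheless needs only \emph{one} radial variable if the sites are treated one at
a time. Lloyd's identity then survives as an inequality, and the inequality has
the sign we need. For a general density we extract an approximate Cauchy component
in infinitesimal steps. Most of the work consists in estimating the error caused
by the missing Cauchy tails.

In this way we prove \eqref{eq:conj} for the Lloyd model, and for regular positive
densities with $\int|\log\rho|(1+v^2)^{-1}\diff v<\infty$. For lighter tails we fall
short of \eqref{eq:conj} by a factor $(W/k)^{o(1)}$. In the Gaussian case we obtain
$\xi\leq CW\exp(C\sqrt{\log W})$. Compactly supported distributions are not
covered, and we prove no lower bound on $\xi$.

\paragraph{Overview.}
Section \ref{sec:main1} contains the radial formula and the two bounds on $\E[F]$,
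for an arbitrary finite set $\Lambda$. Section \ref{sec:main2} states the
consequences for wires. The two groups of results are proved in Sections
\ref{sec:radial} and \ref{sec:wires}, respectively. Appendix \ref{app} constructs
the truncated Cauchy generator used for general densities.

\section{Main results}

\subsection{Radial variables for twisted determinants}\label{sec:main1}

It is convenient to let the absorption depend on the site, $\eta\in(0,\infty)^\Lambda$.
As usual for non-Hermitian matrices \cite{FZ97}, we double the space and set
\begin{align*}
\cH_u\coloneqq\begin{pmatrix}\eta&K\\K^t&-\eta\end{pmatrix},\qquad
\tau\coloneqq\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
F(\eta,u,V)\coloneqq\frac12\log\Big|\frac{\det\cH_u}{\det\cH_0}\Big| .
\end{align*}
For constant $\eta$ this agrees with \eqref{eq:F}. The symmetric part of $\tau\cH_u$
is $\diag(\eta,\eta)$. Hence the symmetric matrix $\Gamma\coloneqq\cH_u^{-1}$ exists,
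$\|\Gamma\|\leq1/\min\eta$, and $\Gamma\tau$ has positive diagonal entries.
Differentiating $\log|\det\cH_{\theta u}|$ in $\theta\in[0,1]$, we see that $F$ is a
bounded function of $V$.

Let $\Gamma_{yx}$ be the $2\times2$ block of $\Gamma$ belonging to the sites $y,x$.
We write
\begin{align*}
\Gamma_{yy}=\begin{pmatrix}p_y&b_y\\b_y&-q_y\end{pmatrix},\quad p_y,q_y>0,
\qquad\text{and}\qquad \tilde G_y\coloneqq b_y+i\sqrt{p_yq_y}.
\end{align*}
Let $G\coloneqq(M-i\eta)^{-1}$ and $G_y\coloneqq G_{yy}$. Taking real and imaginary
parts in $(M-i\eta)G=1$ shows that
\begin{align}\label{eq:untwisted}
\Gamma_{yx}=\begin{pmatrix}\im G_{yx}&\re G_{yx}\\\re G_{yx}&-\im G_{yx}\end{pmatrix}
\quad\text{and}\quad\tilde G_y=G_y\qquad\text{if }u=0 .
\end{align}
For a finite signed measure $\nu$ on $\R$ we put
$\hat\nu(t)\coloneqq\int\eto^{-itv}\nu(\mathrm dv)$. The open upper half-plane is
denoted by $\C_+$.

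\begin{prop}[Radial formula]\label{prop:radial}
Fix $y\in\Lambda$. The numbers $\Sigma_y\coloneqq V_y-1/G_y$ and
$\tilde\Sigma_y\coloneqq V_y-1/\tilde G_y$ lie in $\C_+$ and do not depend on $V_y$.
There is $c_y\in\R$, also independent of $V_y$, with the following properties.
\begin{enumerate}[(i)]
\item For all $\delta\geq0$, with equality if $\delta=0$,
\begin{align}\label{eq:onesite}
F(\eta+\delta 1_{\{y\}},u,V)\geq
c_y+\log\bigg|\frac{V_y-i\delta-\tilde\Sigma_y}{V_y-i\delta-\Sigma_y}\bigg| .
\end{align}
In particular $\partial F/\partial\eta_y\geq\im(\tilde G_y-G_y)$.
\item For every finite signed measure $\nu$,
\begin{align}\label{eq:radial}
\int F\,\nu(\mathrm dV_y)=c_y\,\hat\nu(0)
+\re\int_0^\infty\big(\eto^{i\Sigma_yr^2}-\eto^{i\tilde\Sigma_yr^2}\big)\,
\hat\nu(r^2)\,\frac{2\diff r}{r}.
\end{align}
\end{enumerate}
\end{prop}

\begin{proof}
See Section \ref{sec:proof1}.
\end{proof}

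\begin{rem}
It matters that $A$ is real. For complex Hermitian $A$ the entry $b_y$ need not be
real, and the proof of \eqref{eq:onesite} fails. Nor is \eqref{eq:conj} expected in
that generality, because of the edge channels of a quantum Hall strip.
\end{rem}

The first consequence is an inequality of Lloyd type.

\begin{theo}\label{theo:cauchy}
Let the $V_y$ be independent with the Cauchy density
$\pi^{-1}\lambda/(\lambda^2+v^2)$. For every real symmetric $A$, every $u$ and every
$\eta>0$,
\[
\E[F(\eta,u,V)]\leq F(\eta+\lambda,u,0).
\]
\end{theo}

\begin{proof}[Idea of the proof]
In \eqref{eq:radial} the factor $\eto^{-\lambda r^2}$ shifts $\Sigma_y$ and
$\tilde\Sigma_y$ by $i\lambda$. Then \eqref{eq:onesite} applies. See Section
\ref{sec:proof1}.
\end{proof}

We now turn to other distributions.

\begin{defi}\label{def:regular}
A probability density $\rho\in C^2(\R)$ is \emph{regular} if it is strictly
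positive, monotone near $+\infty$ and near $-\infty$, and
$|\rho^{(j)}(v)|\leq C(1+|v|)^{-2-j}$ for $j=0,1,2$. For $R,T\geq1$ we then set
\begin{align*}
m(R)\coloneqq\min_{|v|\leq R}\rho(v),\qquad
\Omega(T)\coloneqq\int_1^\infty\min\Big\{\log T,\ \log\frac1{m(R)}\Big\}\frac{\diff R}{R^2}.
\end{align*}
\end{defi}

Regularity is preserved under scaling, so it places no restriction on the strength
of the disorder. By dominated convergence we always have $\Omega(T)=o(\log T)$ as
$T\to\infty$. Since $m(R)=\min\{\rho(R),\rho(-R)\}$ for large $R$, the function $\Omega$ is
bounded if
\begin{align}\label{eq:krein}
\int_\R\frac{|\log\rho(v)|}{1+v^2}\diff v<\infty .
\end{align}

\begin{example}
The symmetric stable densities of index $1\leq\alpha<2$, the Student densities with at
least one degree of freedom, and the densities proportional to
$\exp(-(1+v^2)^{\alpha/2})$ with $0<\alpha<1$ are regular and satisfy
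\eqref{eq:krein}. A Gaussian density is regular with $\log(1/m(R))\leq CR^2$, so that
$\Omega(T)\leq C\sqrt{\log T}$.
\end{example}

Let $D\geq1$. We call a matrix \emph{$D$-sparse} if each row has at most $D$ non-zero
entries, all of modulus at most $D$. We write $x\sim y$ if $x\neq y$ and $A_{xy}\neq0$.

\begin{theo}\label{theo:general}
Let the $V_y$ be independent with a regular density $\rho$, and let $A$ be real
symmetric and $D$-sparse. There is a constant $C$, depending only on $\rho$ and $D$,
such that the following holds. Let $0<\eta\leq1$ and
$Z\coloneqq\exp\big(C+C\,\Omega(1/\eta)\big)$. If $|u_x-u_y|\leq g\leq1/Z$ for all
$x\sim y$, then
\[
\E[F(\eta,u,V)]\leq Z\,g^2\,|\Lambda| .
\]
\end{theo}

\begin{proof}[Idea of the proof]
We raise the absorption from $\eta$ to a constant, where the bound is trivial. To
pay for an increase $\mathrm ds$ at absorption $s$, we would like to divide
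$\hat\rho(r^2)$ by $\eto^{-r^2\mathrm ds}$. This may create negative tails, so we cut off
the change of density at a radius of order $R(s)$. The error matters only where
$|G_y|$ is of order $1/R(s)$. The potential at a neighbour of $y$ makes this event
rare, even after weighting by the contribution of $y$ to $F$. The remaining error
is absorbed by letting the twist grow slowly. See Section \ref{sec:proof2}.
\end{proof}

\subsection{Applications to disordered wires}\label{sec:main2}

We return to the operator \eqref{eq:model}. For Cauchy disorder the bound is
explicit and needs no assumption on the cross-section.

\begin{theo}[Lloyd model]\label{theo:lloyd}
Let $\rho(v)=\pi^{-1}\lambda/(\lambda^2+v^2)$ with $\lambda>0$. For every $W$, every
real symmetric $B$ and every $E\in\R$,
\[
\gamma_k(E)\geq\frac{\min\{\lambda,1\}}{6}\,\frac kW,\qquad k=1,\dots,W .
\]
\end{theo}

\begin{proof}[Idea of the proof]
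Theorem \ref{theo:cauchy} reduces the right-hand side of \eqref{eq:count} to a
Toeplitz determinant. See Section \ref{sec:wires}.
\end{proof}

\begin{theo}[Regular densities]\label{theo:wire}
Let $\rho$ be regular, $D\geq1$ and $E_0>0$. There are $c,C>0$, depending only on
$\rho$, $D$ and $E_0$, such that for every $W$, every real symmetric $D$-sparse $B$
and every $|E|\leq E_0$,
\[
\gamma_k(E)\geq c\,\frac kW\,\eto^{-C\,\Omega(W/k)},\qquad k=1,\dots,W .
\]
In particular, with constants that again depend only on $\rho$, $D$ and $E_0$:
\begin{enumerate}
\item $\xi(E)\leq W^{1+o(1)}$ as $W\to\infty$;
\item if $\rho$ is Gaussian, then $\xi(E)\leq CW\exp(C\sqrt{\log W})$;
\item if $\rho$ satisfies \eqref{eq:krein}, then \eqref{eq:conj} holds and $\xi(E)\leq CW$.
\end{enumerate}
\end{theo}

\begin{proof}[Idea of the proof]
Insert Theorem \ref{theo:general} into \eqref{eq:count}, with $\eta$ a power of
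$k/W$. See Section \ref{sec:wires}.
\end{proof}

A standard argument turns these estimates into statements about eigenfunctions.

\begin{cor}\label{cor:eigen}
In the setting of Theorem \ref{theo:lloyd} or \ref{theo:wire}, almost surely $H$ has
pure point spectrum, and every eigenfunction $\psi$ with eigenvalue $E$ satisfies
\begin{align}\label{eq:decay}
\limsup_{|n|\to\infty}\tfrac1{|n|}\log\|\psi_n\|\leq-\gamma_1(E).
\end{align}
For instance, in the Lloyd model with $\lambda\leq1$ all eigenfunctions decay at least
at the rate $\lambda/(6W)$.
\end{cor}

\section{Radial variables for twisted determinants}\label{sec:radial}

\subsection{Proof of Proposition \ref{prop:radial} and Theorem \ref{theo:cauchy}}\label{sec:proof1}

\begin{proof}[Proof of Proposition \ref{prop:radial}]
Replace $V_y$ by $V_y+w$ and $\eta_y$ by $\eta_y+\delta$. This adds
$X=\left(\begin{smallmatrix}\delta&w\\w&-\delta\end{smallmatrix}\right)$ to the $yy$
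block of $\cH_u$, so it multiplies $\det\cH_u$ by
\begin{align}\label{eq:factor}
\det(1+\Gamma_{yy}X)
&=1+2wb_y+\delta(p_y+q_y)+(w^2+\delta^2)(b_y^2+p_yq_y)\nonumber\\
&=\big|1+(w-i\delta)\tilde G_y\big|^2+\delta\big(\sqrt{p_y}-\sqrt{q_y}\big)^2 .
\end{align}
Here $1+(w-i\delta)\tilde G_y=\tilde G_y\,(V_y+w-i\delta-\tilde\Sigma_y)$, and
$\tilde\Sigma_y\in\C_+$ because $\tilde G_y\in\C_+$. For $\delta=0$ we see that $\det\cH_u$
is a real quadratic polynomial in the potential at $y$, and that $\tilde\Sigma_y$ is
its root in $\C_+$. Thus $\tilde\Sigma_y$ does not depend on $V_y$. The same holds for
$\cH_0$ and $\Sigma_y$. This gives equality in \eqref{eq:onesite} for $\delta=0$, with
$c_y$ determined by the leading coefficients.

The last term in \eqref{eq:factor} is non-negative, and by \eqref{eq:untwisted} it
vanishes for $u=0$. This proves \eqref{eq:onesite} for $\delta>0$. Differentiating at
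$\delta=0$ gives the bound on $\partial F/\partial\eta_y$.

For (ii) we use an identity that matches the one-site case of the polar representation
\cite[Theorem 2.2]{DL20}, which consists of a boundary term and one radial integral:
\begin{align}\label{eq:DL}
\int\frac{\zeta'-v}{\zeta-v}\,\nu(\mathrm dv)
=\hat\nu(0)-i(\zeta'-\zeta)\int_0^\infty\eto^{i\zeta r^2}\hat\nu(r^2)\,2r\diff r,
\qquad\zeta,\zeta'\in\C_+ .
\end{align}
In the generality stated here it can be checked directly, from
$(\zeta-v)^{-1}=-i\int_0^\infty\eto^{i(\zeta-v)r^2}2r\diff r$ and Fubini's theorem.
Differentiate \eqref{eq:DL} in $\zeta'$, and integrate in $\zeta$ along the segment
from $\Sigma_y$ to $\tilde\Sigma_y$. The result is
\[
\int\log\frac{\tilde\Sigma_y-v}{\Sigma_y-v}\,\nu(\mathrm dv)
=\int_0^\infty\big(\eto^{i\Sigma_yr^2}-\eto^{i\tilde\Sigma_yr^2}\big)\hat\nu(r^2)\,\frac{2\diff r}r .
\]
Its real part, together with (i) for $\delta=0$, gives \eqref{eq:radial}.
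\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:cauchy}]
For the Cauchy law $\hat\nu(r^2)=\eto^{-\lambda r^2}$. The right-hand side of
\eqref{eq:radial} is then the same as for the point mass at $0$, with
$\Sigma_y+i\lambda$ and $\tilde\Sigma_y+i\lambda$ in place of $\Sigma_y$ and
$\tilde\Sigma_y$. By \eqref{eq:onesite},
\[
\int F(\eta,u,V)\,\nu(\mathrm dV_y)
=c_y+\log\bigg|\frac{\tilde\Sigma_y+i\lambda}{\Sigma_y+i\lambda}\bigg|
\leq F(\eta+\lambda1_{\{y\}},u,V)\big|_{V_y=0}.
\]
This holds for site-dependent $\eta$ and for all values of the other potentials.
Apply it to the sites one after another.
\end{proof}

\subsection{Proof of Theorem \ref{theo:general}}\label{sec:proof2}

In this subsection $\eta\in(0,1]$ is constant, $A$ is $D$-sparse, and
$|u_x-u_y|\leq g\leq1$ for $x\sim y$. Constants depend only on $\rho$ and $D$. The
norm $\|\cdot\|$ is the operator norm.

\paragraph{The contribution of a single site.}
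We switch on the twist along $\theta u$, $0\leq\theta\leq1$, and denote
$\theta$-derivatives by dots. Let $\Gamma_y$ be the $2\times2|\Lambda|$ matrix formed by
the two rows of $\Gamma$ at $y$. Define
\begin{align*}
I_y(\theta)\coloneqq\eta\,\|\Gamma_y(\theta)\,(u-u_y)\|_\HS^2,\qquad
\Theta_y\coloneqq\int_0^1I_y(\theta)\diff\theta .
\end{align*}
The symbol $\tilde G_y$ always refers to $\theta=1$.

\begin{lemma}\label{lem:local}
For all $V$, all $\theta\in[0,1]$, all $y$ and all $x\sim y$,
\begin{align}
|F(\eta,u,V)|&\leq C\eta^{-2}g^2|\Lambda|,\label{eq:trivial}\\
\eta\sum_{z\in\Lambda}\Theta_z&=\dot F|_{\theta=1},\label{eq:sum}\\
\max\{p_y(\theta),q_y(\theta)\}&\leq2(\im G_y+\Theta_y),\label{eq:pq}\\
|\tilde G_y-G_y|&\leq10\,\Theta_y,\label{eq:diag}\\
\|\Gamma_{yx}(\theta)\|^2&\leq C\big(|G_{yx}|^2+\Theta_y(\im G_x+\Theta_x)\big).\label{eq:off}
\end{align}
\end{lemma}

\begin{proof}
Write $\cH=\cH_{\theta u}$ and $K=\eto^{\theta u}M\eto^{-\theta u}$. Since
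$\cH^2=\diag(\eta^2+KK^t,\eta^2+K^tK)$ and $\Gamma=\cH\,\cH^{-2}$ is symmetric,
\begin{gather*}
p_y=\eta(\eta^2+KK^t)^{-1}_{yy},\qquad q_y=\eta(\eta^2+K^tK)^{-1}_{yy},\\
b_y=\big(K(\eta^2+K^tK)^{-1}\big)_{yy}=\big(K^t(\eta^2+KK^t)^{-1}\big)_{yy}.
\end{gather*}
The map $\theta\mapsto-\theta$ exchanges $K$ and $K^t$. Therefore $F$, $b_y$ and
$p_y+q_y$ are even in $\theta$. In particular $F=\dot F=0$ at $\theta=0$. The bound
\eqref{eq:trivial} now follows from
$\ddot F=\frac12\trace(\Gamma\ddot\cH-\Gamma\dot\cH\Gamma\dot\cH)$, together with
$\|\dot\cH\|\leq Cg$ and $\|\ddot\cH\|\leq Cg^2$.

Next we use $\tau\cH+\cH\tau=2\eta$. It implies $\Gamma\tau+\tau\Gamma=2\eta\Gamma^2$.
Consequently
\begin{align}\label{eq:ward}
\eta\,\Gamma_y\Gamma_y^t=\diag(p_y,q_y),
\end{align}
and the symmetric matrix $S\coloneqq2\eta\Gamma-\tau$ satisfies $S^2=1$. It also implies
$\dot\cH=\tau[u,\cH]=\tau u\cH+\cH\tau u-2\eta u$. From $\dot\Gamma=-\Gamma\dot\cH\Gamma$ we
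obtain
\begin{gather}
\dot\Gamma=2\eta\,\Gamma u\Gamma-\Gamma\tau u-\tau u\Gamma,\label{eq:Gdot}\\
\dot S=SuS-u,\qquad\ddot S=2SuSuS-u^2S-Su^2 .\label{eq:Sdot}
\end{gather}
As $\trace\tau u=0$, we have $\dot F=\frac12\trace\Gamma\dot\cH=-\frac12\trace Su$. Hence
\[
\ddot F=\tfrac12\trace(u^2-SuSu)=\tfrac14\|[S,u]\|_\HS^2
=\eta^2\|[\Gamma,u]\|^2_\HS=\eta\sum_zI_z ,
\]
and \eqref{eq:sum} follows by integration.

Adding a constant to $u$ changes neither $K$ nor any $I_z$, so we may assume
$u_y=0$. By \eqref{eq:Gdot}, $\dot\Gamma_{yy}=2\eta\,\Gamma_yu\Gamma_y^t$. The
Cauchy--Schwarz inequality and \eqref{eq:ward} give $|\dot p_y|\leq2\sqrt{p_yI_y}$, and
likewise for $q_y$. Thus
\begin{align}\label{eq:roots}
\Big|\sqrt{p_y(\theta)}-\sqrt{\im G_y}\Big|\leq\sqrt{\Theta_y},\qquad
\Big|\sqrt{q_y(\theta)}-\sqrt{\im G_y}\Big|\leq\sqrt{\Theta_y},
\end{align}
which proves \eqref{eq:pq}.

The rows of $Su$ at $y$ are $2\eta\,\Gamma_yu$. By \eqref{eq:Sdot},
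$\ddot\Gamma_{yy}=4\eta\,(\Gamma_yu)S(\Gamma_yu)^t$, so $\|\ddot\Gamma_{yy}\|\leq4I_y$. Since
$b_y$ and $p_y+q_y$ are even, Taylor's formula gives at $\theta=1$
\[
|b_y-\re G_y|\leq4\Theta_y,\qquad\big|\tfrac12(p_y+q_y)-\im G_y\big|\leq4\Theta_y .
\]
Moreover $\frac12(p_y+q_y)-\sqrt{p_yq_y}=\frac12(\sqrt{p_y}-\sqrt{q_y})^2\leq2\Theta_y$ by
\eqref{eq:roots}. These three bounds add up to \eqref{eq:diag}.

Finally $\dot\Gamma_{yx}=2\eta\,\Gamma_yu\Gamma_x^t-u_x\Gamma_{yx}\tau$, so by \eqref{eq:ward}
\[
\|\dot\Gamma_{yx}\|\leq2\sqrt{I_y\max\{p_x,q_x\}}+g\|\Gamma_{yx}\| .
\]
By \eqref{eq:untwisted}, $\|\Gamma_{yx}(0)\|=|G_{yx}|$. Gronwall's inequality and
\eqref{eq:pq} at the site $x$ yield \eqref{eq:off}.
\end{proof}

\paragraph{The cost of the missing tails.}
Let $\cL$ be the generator of the Cauchy process,
$\widehat{\cL f}(t)=-|t|\hat f(t)$. Apply \eqref{eq:radial} to the measure
$\nu=\cL\rho\diff v$, for which $\hat\nu(r^2)=-r^2\hat\rho(r^2)$. Since
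$\re\int_0^\infty\eto^{i(\zeta-v)r^2}2r\diff r=\im(v-\zeta)^{-1}$, we find
\begin{align}\label{eq:generator}
\int F\,\cL\rho(V_y)\diff V_y=\int\im(\tilde G_y-G_y)\,\rho(V_y)\diff V_y .
\end{align}
For $R\geq1$, Lemma \ref{lem:trunc} provides a substitute $\phi_R$ for $\cL\rho$ that is
supported in $[-2R,2R]$. The error made by using it is
\[
\cE_y\coloneqq\Big|\int F\,(\cL\rho-\phi_R)(V_y)\diff V_y\Big| .
\]

\begin{lemma}\label{lem:error}
Let the potentials be independent with a density $\nu$ such that
$\rho/2\leq\nu\leq2\rho$, and let $\E_\nu$ be the corresponding expectation. Then
\[
\E_\nu[\cE_y]\leq\frac CR\,\E_\nu\Big[g^2+\Theta_y+\sum_{x\sim y}\Theta_x\Big].
\]
\end{lemma}

\begin{proof}
\emph{Step 1: pointwise bounds.}
Since $\cE_y$ does not depend on $V_y$, it suffices to estimate its expectation on
the event $|V_y|\leq1$, whose probability is bounded below. We work on this event.
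There $R+|V_y-\zeta|\leq2(R+|\zeta|)$ for all $\zeta$. Proposition \ref{prop:radial}(i)
with $\delta=0$ and Lemma \ref{lem:trunc} give
\[
\cE_y\leq\frac{C\,|\tilde\Sigma_y-\Sigma_y|}{(R+|V_y-\Sigma_y|)(R+|V_y-\tilde\Sigma_y|)}
=\frac{C\,|\tilde G_y-G_y|}{(1+R|G_y|)(1+R|\tilde G_y|)} .
\]
With \eqref{eq:diag} we deduce
\begin{gather}
\cE_y\leq\frac CR,\qquad\qquad\cE_y\leq\frac{C\Theta_y}{R\,|G_y|},\label{eq:E1}\\
\cE_y\leq\frac{C\Theta_y}{(1+R|G_y|)^2}\qquad\text{if }20\,\Theta_y\leq|G_y| .\label{eq:E2}
\end{gather}

\emph{Step 2: choice of a neighbour.}
If $|G_y|\geq1/(2D+4)$, then $\cE_y\leq C\Theta_y/R$ by \eqref{eq:E1}. Otherwise the
equation
\[
(A_{yy}+V_y-i\eta)\,G_y+\sum_{x\sim y}A_{yx}G_{xy}=1
\]
shows that $|G_{xy}|\geq c_0\coloneqq1/(2D^2)$ for some $x\sim y$. If $\Theta_x>1$, then
$\cE_y\leq C\Theta_x/R$ by \eqref{eq:E1}. For the remaining case fix $x\sim y$, fix all
potentials except $t\coloneqq V_x$, and put
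\[
\mathcal B\coloneqq\{t\in\R:\ |G_{xy}(t)|\geq c_0,\ \Theta_x(t)\leq1\}.
\]
It is enough to prove
\begin{align}\label{eq:goal}
\int_{\mathcal B}\cE_y\,\rho(t)\diff t\leq\frac CR\int_\R(g^2+\Theta_y+\Theta_x)\,\rho(t)\diff t .
\end{align}
For $j\in\Z$ let $Q_j=[j,j+1]$. Let $Q_j'=Q_{j-1}$ if $j\geq0$, and $Q_j'=Q_{j+1}$ if $j<0$.
As $\rho$ is positive, continuous and monotone near infinity,
$\sup_{Q_j}\rho\leq C\inf_{Q_j'}\rho$. Each interval occurs at most twice among the
$Q_j'$. So \eqref{eq:goal} follows once we show, for each $j$, that
\begin{align}\label{eq:cell}
\int_{\mathcal B\cap Q_j}\cE_y\diff t\leq\frac{C\bar\Theta}R,\qquad\text{where}\quad
\bar\Theta\coloneqq\int_{Q_j'}(g^2+\Theta_y+\Theta_x)\diff t' .
\end{align}

\emph{Step 3: comparison of two values of $V_x$.}
Let $t\in\mathcal B\cap Q_j$ and $t'\in Q_j'$, so that $|t-t'|\leq2$. For each $\theta$ the
resolvent identity reads
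\[
\Gamma_y(t)=\Gamma_y(t')+(t'-t)\,\Gamma_{yx}(t)
\begin{pmatrix}0&1\\1&0\end{pmatrix}\Gamma_x(t').
\]
Multiply from the right by $u-u_y$. Using $|u_x-u_y|\leq g$ and \eqref{eq:ward}, we get
\[
I_y(t)\leq2I_y(t')+16\,\|\Gamma_{yx}(t)\|^2\,\big(I_x+g^2(p_x+q_x)\big)(t').
\]
Insert \eqref{eq:off} at $t$ and \eqref{eq:pq} at $t'$, and integrate over
$\theta\in[0,1]$ and $t'\in Q_j'$. Since $\int_\R\im G_x\diff t'=\pi$ and $t\in\mathcal B$,
the result is
\[
\Theta_y(t)\leq C\bar\Theta\,\Big(|G_{xy}(t)|^2+\Theta_y(t)\big(1+\im G_x(t)\big)\Big).
\]
The matrix $G$ is symmetric, so $G_y'\coloneqq\partial_tG_y=-G_{xy}^2$. Hence each
$t\in\mathcal B\cap Q_j$ satisfies at least one of
\[
\text{(a)}\quad1\leq C\bar\Theta\,(1+\im G_x),\qquad\qquad
\text{(b)}\quad\Theta_y\leq C\bar\Theta\,|G_y'| .
\]

\emph{Step 4: integration over $t$.}
The set of $t\in Q_j$ satisfying (a) has measure at most $C(1+\pi)\bar\Theta$. By
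\eqref{eq:E1} it contributes at most $C\bar\Theta/R$ to \eqref{eq:cell}.

By Cramer's rule, $G_y$ is a quotient of two affine functions of $t$. We may assume
that it is not constant, since otherwise $\mathcal B$ is empty. Thus
$|G_y'/G_y|\leq|t-z_1|^{-1}+|t-z_2|^{-1}$ for some $z_1,z_2\in\C$. If (b) holds and
$20\,\Theta_y>|G_y|$, then $C\bar\Theta\,|G_y'/G_y|\geq1$. Such $t$ form a set of measure at
most $C\bar\Theta$, and we use \eqref{eq:E1} again.

If (b) holds and $20\,\Theta_y\leq|G_y|$, we use \eqref{eq:E2}. The function $G_y$ is
bounded on $\R$, so it maps $\R$ injectively into a circle. Its real and imaginary
parts therefore take each value at most twice. Using
$|G_y'|\leq|\re G_y'|+|\im G_y'|$, we bound the contribution of these $t$ by
\[
C\bar\Theta\int_\R\frac{|G_y'|\diff t}{(1+R|G_y|)^2}
\leq4C\bar\Theta\int_\R\frac{\diff a}{(1+R|a|)^2}=\frac{8C\bar\Theta}R .
\]
This proves \eqref{eq:cell}.
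\end{proof}

\paragraph{Raising the absorption.}
We now combine the two lemmas.

\begin{proof}[Proof of Theorem \ref{theo:general}]
Let $0<\eta_0\leq m(2)^2$ be a small constant. For $\eta\geq\eta_0$ the claim follows from
\eqref{eq:trivial}, so let $\eta<\eta_0$. For $s\in[\eta,\eta_0]$ let $R(s)$ be the largest
$R\geq1$ with $m(2R)\geq\sqrt s$, and define
\[
\rho_s\coloneqq\rho-\int_\eta^s\phi_{R(s')}\diff s' .
\]
By Lemma \ref{lem:trunc}, $\int\rho_s=1$ and $|\phi_{R(s)}|\leq C\rho/\sqrt s$. Therefore
\begin{align}\label{eq:close}
|\rho_s-\rho|\leq C\sqrt s\,\rho\leq\rho/2
\end{align}
if $\eta_0$ is small enough. In particular $\rho_s$ is a probability density. Write
$\E_s$ for $\E_{\rho_s}$. With a constant $C_1$ to be chosen, put
\begin{gather*}
\varepsilon(s)\coloneqq C_1\Big(\frac1{R(s)}+\sqrt s\Big),\qquad
\beta(s)\coloneqq\exp\int_\eta^s\varepsilon(s')\frac{\diff s'}{s'},\\
f(s)\coloneqq\E_s\big[F(s,\beta(s)u,V)\big].
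\end{gather*}
We have to bound $f(\eta)$. For $R\geq1$ the condition $R>R(s)$ means $s>m(2R)^2$. Hence
\[
\int_\eta^{\eta_0}\frac{\diff s}{sR(s)}
\leq\int_1^\infty\min\Big\{\log\frac1\eta,\ 2\log\frac1{m(2R)}\Big\}\frac{\diff R}{R^2}
\leq4\,\Omega(1/\eta),
\]
and so
\begin{align}\label{eq:beta}
\beta(s)\leq\beta(\eta_0)\leq\exp\big(2C_1+4C_1\Omega(1/\eta)\big).
\end{align}
If the constant in $Z$ is at least $4C_1$, then $\beta(s)g\leq1$. Thus Lemmas
\ref{lem:local} and \ref{lem:error} apply with absorption $s$, twist $\beta(s)u$ and
radius $R(s)$, and their constants do not depend on $C_1$. From now on $G_y$,
$\tilde G_y$, $\Theta_y$ and $\cE_y$ refer to these data.

The function $F$ and its first derivatives in the absorption and the twist are
bounded uniformly in $V$ and $s\in[\eta,\eta_0]$. So $f$ is absolutely continuous, and
we may differentiate under the integral. The absorption, the density and the twist
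give one term each. By \eqref{eq:sum}, for almost every $s$,
\[
f'(s)=\sum_y\E_s\Big[\frac{\partial F}{\partial\eta_y}
-\int F\,\phi_{R(s)}(V_y)\diff V_y+\varepsilon(s)\,\Theta_y\Big].
\]
Use in turn Proposition \ref{prop:radial}(i), then \eqref{eq:close} with
\eqref{eq:diag}, and finally \eqref{eq:generator}:
\begin{align*}
\int\frac{\partial F}{\partial\eta_y}\,\rho_s\diff V_y
&\geq\int\im(\tilde G_y-G_y)\,\rho\diff V_y-C\sqrt s\int\Theta_y\,\rho_s\diff V_y\\
&\geq\int F\,\phi_{R(s)}\diff V_y-\cE_y-C\sqrt s\int\Theta_y\,\rho_s\diff V_y .
\end{align*}
Each site has at most $D$ neighbours, so Lemma \ref{lem:error} gives
\[
f'(s)\geq\Big(\varepsilon(s)-\frac C{R(s)}-C\sqrt s\Big)\sum_y\E_s[\Theta_y]
-C\beta(s)^2g^2|\Lambda| .
\]
Choose $C_1$ so that the bracket is non-negative. Integrating, and applying
\eqref{eq:trivial} at absorption $\eta_0$, we conclude that
\[
f(\eta)\leq f(\eta_0)+C\beta(\eta_0)^2g^2|\Lambda|\leq C'\beta(\eta_0)^2g^2|\Lambda| .
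\]
In view of \eqref{eq:beta} this is the assertion.
\end{proof}

\section{Applications to disordered wires}\label{sec:wires}

\subsection{Proof of Theorem \ref{theo:lloyd}}

\begin{proof}
Take $\Lambda$ and $u$ as in Proposition \ref{prop:count}, and let
$\mu\coloneqq\lambda+\eta$. By Theorem \ref{theo:cauchy} we need to estimate $F(\mu,u,0)$.
An orthogonal diagonalization of $B$ commutes with $u$ and splits the wire into $W$
chains. In each chain $K$ is a tridiagonal Toeplitz matrix with entries
$\eto^g,a,\eto^{-g}$, where $a$ is an eigenvalue of $B-E$.

Replacing $K$ by the corresponding circulant matrix is a bounded perturbation of
rank two. It changes $\log\det(\mu^2+K^tK)$ by an amount that is bounded in $n$. The
circulant is normal, with eigenvalues $w(2\pi j/n+ig)$, where $w(z)\coloneqq a+2\cos z$.
So the chain contributes $\Phi(g)-\Phi(0)$ to $\lim\frac1nF(\mu,u,0)$, where
\[
\Phi(g)\coloneqq\frac1{4\pi}\int_0^{2\pi}\log\big(\mu^2+|w(\varphi+ig)|^2\big)\diff\varphi .
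\]
The function $\Phi$ is even. By periodicity in $\varphi$, we may replace $\partial_g^2$
under the integral by the Laplacian in $(\varphi,g)$. This gives
\[
\Phi''(g)=\frac1\pi\int_0^{2\pi}\frac{\mu^2|w'|^2}{(\mu^2+|w|^2)^2}\diff\varphi .
\]
Write $w=X+iY$, with $X=a+2\cosh g\cos\varphi$ and $Y=-2\sinh g\sin\varphi$. For $g\geq0$,
\[
|w'|^2\leq2\cosh g\,|\partial_\varphi X|+2\sinh g\,|\partial_\varphi Y| .
\]
Each of $X$ and $Y$ is monotone on two complementary arcs, and
$\int_\R\mu^2(\mu^2+x^2)^{-2}\diff x=\pi/(2\mu)$. Hence $\Phi''(g)\leq2\eto^g/\mu$, and
$\Phi(g)-\Phi(0)\leq\eto^gg^2/\lambda$. Letting $\eta\to0$ in \eqref{eq:count}, we arrive at
\[
k\gamma_k\geq\sum_{j=1}^k\gamma_j\geq kg-W\eto^gg^2/\lambda\qquad\text{for all }g>0 .
\]
Choose $g=\min\{\lambda,1\}\,k/(4W)$. Then $\eto^g\leq\frac43$, and the right-hand side is
at least $\min\{\lambda,1\}\,k^2/(6W)$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:wire}}

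\begin{proof}
In Proposition \ref{prop:count} the matrix $A$ is $(D+E_0+3)$-sparse, so Theorem
\ref{theo:general} applies. Put $T\coloneqq W/k$ and $\eta\coloneqq(aT)^{-3}$, with a
constant $a\geq1$ to be chosen, and let $Z$ be as in that theorem. Since
$\Omega=o(\log)$, we have $Z\leq C_2aT$ with $C_2$ independent of $a$ and $T$. Take
$g\coloneqq1/(2ZT)$, which is at most $1/Z$. Dividing \eqref{eq:count} by $k$, we obtain
\[
\gamma_k\geq g-TZg^2-\pi\|\rho\|_\infty T\eta
=\frac1{4ZT}-\frac{\pi\|\rho\|_\infty}{a^3T^2}\geq\frac1{8ZT},
\]
provided $a^2\geq8\pi\|\rho\|_\infty C_2$. By the definition of $\Omega$,
$\Omega((aT)^3)\leq3\,\Omega(T)+3\log a$, and the main estimate follows. The three special
cases follow from the properties of $\Omega$ listed after Definition \ref{def:regular}.
\end{proof}

\subsection{Proof of Corollary \ref{cor:eigen}}

\begin{proof}
We recall the classical spectral averaging argument (cf.\ \cite{KS88,AW15}). Fix $E$.
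Since $\gamma_1(E)>0$, Oseledets' theorem shows that almost surely every polynomially
bounded solution near $+\infty$ or $-\infty$ decays there at rate at least
$\gamma_1(E)$. This property does not involve $V_0$ and $V_1$. By Fubini's theorem,
almost surely it holds for all $E$ outside a Lebesgue null set $\mathcal N$ that does
not depend on $V_0,V_1$.

The spectral measure of a basis vector, averaged over the potential at its site, is
absolutely continuous. The $2W$ basis vectors of the slices $0$ and $1$ form a cyclic
family. So almost surely the spectral projection of $\mathcal N$ vanishes, and in
particular no eigenvalue lies in $\mathcal N$. This gives \eqref{eq:decay}. Spectrally
almost every $E$ admits a non-zero polynomially bounded solution of $H\psi=E\psi$, and
for $E\notin\mathcal N$ this solution is square summable. Hence the spectrum is pure
point.
\end{proof}

\begin{appendix}

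\section{Truncation of the Cauchy generator}\label{app}

For $f\in C^2(\R)$ with $f$ and $f''$ bounded and integrable,
\begin{align}\label{eq:L}
\cL f(v)=\frac1{2\pi}\int_\R\frac{f(v+w)+f(v-w)-2f(v)}{w^2}\diff w .
\end{align}
Thus $\|\cL f\|_p\leq C(\|f\|_p+\|f''\|_p)$ for $p=1,\infty$, and $\int\cL f=0$.

\begin{lemma}\label{lem:trunc}
Let $\rho$ be regular. There are real functions $\phi_R$, $R\geq1$, jointly continuous
in $R$ and $v$, and a constant $C=C(\rho)$ with the following properties. The function
$\phi_R$ is supported in $[-2R,2R]$, $\int\phi_R=0$, $|\phi_R|\leq C$, and for all
$\zeta,\tilde\zeta\in\C_+$
\begin{align}\label{eq:trunc}
\bigg|\int(\cL\rho-\phi_R)(v)\,\log\Big|\frac{v-\tilde\zeta}{v-\zeta}\Big|\diff v\bigg|
\leq\frac{C\,|\tilde\zeta-\zeta|}{(R+|\zeta|)(R+|\tilde\zeta|)} .
\end{align}
\end{lemma}

\begin{proof}
Fix a smooth $\chi:\R\to[0,1]$ that is supported in $[-1,1]$ and equals $1$ on
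$[-\frac12,\frac12]$. Fix also a smooth real function $\kappa$ with $\int\kappa=0$ and
$\kappa(v)=1/(\pi v^2)$ for $|v|\geq1$. Set
\begin{gather*}
\rho_1\coloneqq\chi(\cdot/R)\,\rho,\qquad\rho_2\coloneqq\rho-\rho_1,\qquad
\kappa_R\coloneqq R^{-2}\kappa(\cdot/R),\\
\phi_R\coloneqq\cL\rho_1-\kappa_R*\rho_1 .
\end{gather*}
By \eqref{eq:L}, the two terms of $\phi_R$ cancel for $|v|>2R$. Each of them is
continuous, is bounded uniformly in $R$, and has integral zero. It remains to prove
\eqref{eq:trunc} for $h\coloneqq\cL\rho-\phi_R=\cL\rho_2+\kappa_R*\rho_1$.

For $f\in L^2(\R)$ and $\zeta\in\C_+$ let
\[
\cC f(\zeta)\coloneqq\int\frac{f(v)}{v-\zeta}\diff v=i\int_0^\infty\eto^{it\zeta}\hat f(t)\diff t .
\]
The second expression shows that $|\cC f|\leq C\|f\|_{H^1}$. If $\int f=0$ and
$|f^{(j)}(v)|\leq C(1+|v|)^{-3-j}$ for $j=0,1$, then $f$ and $v^2f$ are bounded in $H^1$,
and $\zeta^2\,\cC f=\cC(v^2f)-\int vf$. For such $f$ we therefore have
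\begin{align}\label{eq:Cdecay}
|\cC f(\zeta)|\leq C(1+|\zeta|)^{-2}.
\end{align}
By regularity of $\rho$, this applies to $f(v)=R^3\rho_2'(Rv)$, uniformly in $R$. Since
$\cC$ only involves the half-line $t\geq0$,
\[
|\cC\cL\rho_2(\zeta)|=|\cC\rho_2'(\zeta)|=R^{-3}|\cC f(\zeta/R)|\leq C(R+|\zeta|)^{-2}.
\]
The function $\kappa_0(v)\coloneqq\pi^{-1}(v^2-1)(1+v^2)^{-2}$ has integral zero, and
$\cC\kappa_0(\zeta)=i(\zeta+i)^{-2}$. The difference $\kappa-\kappa_0$ satisfies the
assumptions of \eqref{eq:Cdecay}. So \eqref{eq:Cdecay} also holds for $\kappa$. As
$\rho_1$ is supported in $[-R,R]$,
\[
|\cC(\kappa_R*\rho_1)(\zeta)|
\leq\frac1{R^2}\int\rho_1(w)\,\Big|\cC\kappa\Big(\frac{\zeta-w}R\Big)\Big|\diff w
\leq C(R+|\zeta|)^{-2}.
\]

Now consider $U(z)\coloneqq\int h(v)\log\big|\frac{v-Rz}{v-i}\big|\diff v$ on $\C_+$. We have
shown that $|\nabla U(z)|=R\,|\cC h(Rz)|\leq CR^{-1}(1+|z|^2)^{-1}$. In the spherical
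metric $\C_+$ is a hemisphere, hence geodesically convex, and the spherical distance
is comparable to the chordal one. Therefore
\[
|U(\tilde z)-U(z)|\leq\frac CR\,\frac{|\tilde z-z|}{(1+|z|)(1+|\tilde z|)} .
\]
With $z=\zeta/R$ and $\tilde z=\tilde\zeta/R$ this is \eqref{eq:trunc}.
\end{proof}

\end{appendix}

\end{document}
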